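\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[KPZ fluctuations of the line soliton of the KP-II equation]
{KPZ fluctuations of the line soliton of the KP-II equation in thermal equilibrium}
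\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a line soliton of the KP-II equation on a white noise background keeps its shape in law. Its crest is the sum of two counter-propagating stationary solutions of the KPZ equation, up to an error smaller than their $t^{1/3}$ fluctuations.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to determine the long time motion of a line soliton of the Kadomtsev-Petviashvili-II (KP-II) equation
\begin{equation}\label{KP}
\pd_x(\pd_tu+\pd_x^3u+3\pd_x(u^2))+3\pd_y^2u=0,\qquad (x,y)\in\R^2,
\end{equation}
which travels through a sea of waves in thermal equilibrium. The Hamiltonian of \eqref{KP} is indefinite, so the natural equilibrium is the Gibbs measure of the conserved $L^2$ norm, that is, white noise. We normalize it by $\E\, u(\phi)^2=2\|\phi\|_{L^2}^2$. Scaling reduces any other temperature to this one and only changes the amplitude of the soliton.

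Equation \eqref{KP} is globally well-posed in $L^2$ \cite{Bo}, also on the background of a line soliton \cite{MST}. White noise is far outside this theory. For the KdV equation, its invariance was proved in \cite{QV} on the circle and in \cite{KMV} on the line.

The line soliton is $\varphi_c(x-2ct)$, where $\varphi_c(x)=c\cosh^{-2}(\sqrt{c/2}\,x)$. Its stability was predicted in \cite{KP}. Mizumachi and Tzvetkov \cite{MT} proved it for transversally periodic perturbations by means of the Miura transform. Mizumachi \cite{Mi1,Mi2} treated localized perturbations. He showed that the modulations of the crest run along it in both directions at the speed $2\sqrt{2c}$ and obey Burgers equations. See \cite{Po} for the B\"acklund transform in that setting.

These perturbations are eventually left behind, whereas a thermal background never stops hitting the soliton. The crest is then a one dimensional fluctuating medium with two sound modes. Nonlinear fluctuating hydrodynamics \cite{vB,Sp} predicts that the sound modes of a Hamiltonian system belong to the Kardar-Parisi-Zhang (KPZ) class. We prove this for the crest.

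We first have to say what a solution is, since white noise cannot be squared. Consider the heat equation
\begin{equation}\label{heat}
\pd_y\psi=\pd_x^2\psi+u\psi .
\end{equation}
For $v=\pd_x\log\psi$ it reads $u=M_-(v)$, where $M_\pm(v)=\pd_x^{-1}\pd_yv\pm\pd_xv-v^2$ are the Miura transforms. Given two solutions $\psi_\lambda=e^{h_\lambda}$ and $\psi_\mu=e^{h_\mu}$ with increasing ratio, put
$$D=h_\lambda-h_\mu,\qquad w=h_\lambda+h_\mu+\log\pd_xD .$$
We write the KP-II equation in the form
\begin{equation}\label{lax}
\pd_tD+\cJ=0,\qquad \cJ=2\pd_xw\,\pd_yD+2(\pd_yw+\pd_x^2w+u)\pd_xD .
\end{equation}
For smooth functions this is the Lax pair. Indeed, let $\pd_xz=\pd_yu$ and $r_\kappa=\psi_\kappa^{-1}(\pd_t+4\pd_x^3+6u\pd_x+3u_x+3z)\psi_\kappa$ for $\kappa=\lambda,\mu$. A computation gives
$$r_\lambda-r_\mu=\pd_tD+\cJ,\qquad (\pd_y-\pd_x^2-2\pd_xh_\kappa\,\pd_x)r_\kappa=u_t+u_{xxx}+6uu_x+3z_y .$$
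Thus \eqref{lax} forces $\pd_xr_\kappa=0$. Then $u$ solves \eqref{KP}, and so does its B\"acklund transform
\begin{equation}\label{sharp}
u^\sharp=M_+\big(\pd_x\log(\psi_\lambda+\psi_\mu)\big)=u+2\pd_x^2h_\mu+2\pd_x^2\log(1+e^{D}).
\end{equation}
If $u=0$ and $\psi_\kappa=e^{\kappa x+\kappa^2y-4\kappa^3t}$ with $\lambda=-\mu=\sqrt{c/2}$, then $u^\sharp=\varphi_c(x-2ct)$. For $y$-independent $u$ and $\mu=-\lambda$, the $x$-derivative of \eqref{lax} is the equation for the reciprocal of the diagonal Green's function used in \cite{KMV}.

Now let $u$ be white noise and read \eqref{heat} in the It\^o sense. We use the following result of \cite{JRS}. Let $\kappa\in\R$ and let $f$ be continuous with $f(x)/x\to\kappa$ as $|x|\to\infty$. The solution with data $e^f$ at $y=y_0$, divided by its value at the origin, converges almost surely as $y_0\to-\infty$. The limit $\psi_\kappa=e^{h_\kappa}$ does not depend on $f$. The field
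$$\sh=h_0-\E h_0$$
is the centered stationary solution of the KPZ equation.

Fix an even nonnegative $\rho\in C_0^\infty(-1,1)$ with integral one. Let $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$, let $w_\eps$ be the convolution of $w$ with $\rho_\eps$ in $x$, and set
$$\cJ_\eps=2\pd_xw_\eps\,\pd_yD+2\big(\pd_yw_\eps+\pd_x^2w_\eps+u-4\rho_\eps(0)+\tfrac16\big)\pd_xD .$$
Here $u\,\pd_xD$ is an It\^o product and $\pd_yw_\eps\,\pd_xD=\pd_y(w_\eps\pd_xD)-w_\eps\pd_x\pd_yD$. The remaining products make sense on each horizontal line, by \eqref{Dy} below. The subtracted constant is a Galilean change of frame. The dynamics that we study is the following.

\begin{proposition}\label{flow}
For all $\lambda>\mu$ and $\phi\in C_0^\infty(\R^2)$, $\cJ_\eps(\phi)$ converges in mean square to a limit $\cJ(\phi)$ independent of $\rho$. There is a flow $u(t)=\Phi_t(u)$ which preserves white noise, commutes with translations and has the following property. For all $\lambda>\mu$, the function $D$ of $u(t)$ has a unique normalization $D(t)$, by an additive constant, such that
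$$\int D(t)\phi\,dxdy=\int D\phi\,dxdy-\int_0^t\cJ(\phi)\circ\Phi_s\,ds\qquad\text{for all $\phi\in C_0^\infty(\R^2)$.}$$
\end{proposition}

For $\lambda=-\mu=\sqrt{c/2}$, formula \eqref{sharp} defines the line soliton $u^\sharp(t)$ in thermal equilibrium. We will see that $u+2\pd_x^2h_\mu$ and $u+2\pd_x^2h_\lambda$ are white noises. The soliton is the front between them, and its crest $x=\gamma(t,y)$ is the unique zero of $D(t,\cdot,y)$. Our main result is the following.

\begin{theorem}\label{main}
Let $c>0$ and $\lambda=-\mu=\sqrt{c/2}$.

\noindent{\rm (i)} Under the equivalent probability measure with density $\pd_xD(0,0,0)/2\lambda$, the law of $u^\sharp(t,\gamma(t,y)+\cdot\,,y+\cdot)$ does not depend on $(t,y)$.

\noindent{\rm (ii)} There are functions $\sh_+$ and $\sh_-$ of the initial data, each with the law of $\sh$, such that for every $\alpha>2/7$ and all $(t,y)\in\R^2$,
$$
\Big\|\gamma(t,y)-2ct-\frac1{2\lambda}\sum_\pm\sh_\pm\big(2\lambda(4\lambda t\mp y),\,12\lambda t\mp y\big)\Big\|_{L^2(\Omega)}\le C_{c,\alpha}(1+|t|+|y|)^\alpha .
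$$
\end{theorem}

The variable $\sh(0,Y)$ is of exact order $Y^{1/3}$ \cite{BQS}, with the Baik-Rains limit law \cite{BCFV}. So the error is smaller than the nonlinear fluctuations of the two modes. Each mode can be observed in its own frame, which moves at the speed $\pm4\lambda=\pm2\sqrt{2c}$.

\begin{corollary}\label{cor}
Let $\phi\in C_0^\infty(\R^2)$ satisfy $\int\phi(t,y)\,dy=0$ for every $t$. As $L\to\infty$,
$$
L^{-1/3}\int\Big\{\gamma\big(Lt,\pm(4\lambda Lt-L^{2/3}y)\big)-\frac1{2\lambda}\sh_\pm(2\lambda L^{2/3}y,8\lambda Lt)\Big\}\phi(t,y)\,dtdy\to0\quad\text{in $L^2(\Omega)$.}
$$
\end{corollary}

By \cite{QS,Vi,Wu}, the rescaled field $\sh$ converges to the KPZ fixed point with Brownian data. Hence in each sound frame the rescaled slope of the crest converges to the slope of the KPZ fixed point. The randomness enters only through the initial data, and we do not know an earlier proof of this behavior for a Hamiltonian PDE in equilibrium. For comparison, the equilibrium fluctuations of the Toda lattice obtained in \cite{AN} are Gaussian. At $t=0$, the curve $\gamma(0,\cdot)$ is the trajectory of a viscous shock of the stochastic Burgers equation, as studied in \cite{DR,DS}. Our theorem concerns its evolution in $t$. The appearance of KP-II as an equation for KPZ distribution functions \cite{QR} is a different link between the two subjects.

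The proof has two parts. In Sections \ref{s2}--\ref{s5} we obtain $\Phi_t$ as a limit of iterated B\"acklund transforms. This follows the method of commuting flows of \cite{KMV}, with Miwa's discrete times \cite{Mw} as approximations. The B\"acklund transforms preserve white noise because of the Burke property of \cite{OY}. Their relation to the stochastic heat equation goes back to \cite{OW}, and the joint law of the $h_\kappa$ was found in \cite{GRSS}. The iterates of one transform form the O'Connell-Yor polymer. We expand it to third order by forward and backward martingales \cite{LZ}, in the manner of the second order Boltzmann-Gibbs principle \cite{GJ,JM}.

The second part, in Section \ref{s6}, is the main point. The classical phase $\kappa x+\kappa^2y-4\kappa^3t$ has a doubly degenerate critical point in $\kappa$ on the line $(x,y)=(-12\kappa^2t,12\kappa t)$. We show that $h_\kappa$ is almost transported along this line, so that the KP-II time turns into the time $y$ of the KPZ equation. Only differences of two heights satisfy a usable equation. We therefore compare $h_\kappa$, at each scale, with the height of a nearby slope. That slope is close enough for the current $\cJ$ to be small, and far enough for the two heights to occupy different parts of the spectrum.

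Three questions are left open. We understand solutions only in the sense of \eqref{lax} and \eqref{sharp}, and we do not prove that they are limits of classical solutions with mollified data. We make no claim on the joint law of $\sh_+$ and $\sh_-$. Finally, scaling suggests that $2/7$ could be lowered to $1/4$.

Throughout, $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, and $F=O(a)$ means that $\|F\|_p\le C_pa$ for every $p<\infty$.

\section{The B\"acklund transform of Brownian paths}\label{s2}
Let $\cC_\kappa$ be the set of continuous $a:\R\to\R$ with $a(0)=0$ and $a(x)/x\to\kappa$ as $|x|\to\infty$. For $\mu<\lambda$ and $(a_1,a_2)\in\cC_\mu\times\cC_\lambda$, define the \emph{exchange} $(a_1',a_2')\in\cC_\lambda\times\cC_\mu$ by
\begin{equation}\label{ex}
q(x)=\frac{e^{(a_2-a_1)(x)}}{\int_{-\infty}^xe^{a_2-a_1}},\qquad a_1'=a_1+\int_0^xq,\qquad a_2'=a_2-\int_0^xq .
\end{equation}
The exchange is a bijection, because
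\begin{equation}\label{exinv}
q(x)=\frac{e^{(a_2'-a_1')(x)}}{\int_x^\infty e^{a_2'-a_1'}} .
\end{equation}
The following is the Burke property \cite[Theorem 5]{OY}, together with Dufresne's identity.

\begin{lemma}\label{burke}
If $a_1,a_2$ are independent two-sided Brownian motions with drifts $\mu<\lambda$, then $a_1',a_2'$ are independent Brownian motions with drifts $\lambda,\mu$. For each $x$, the variable $q(x)$ has the Gamma law of parameter $\lambda-\mu$ and is independent of the increments of $(a_1',a_2')$ before $x$.
\end{lemma}

Let $I\subset\R$ be a countable set containing $\mathbb Q$.

\begin{proposition}\label{lattice}
There are a standard probability space $\Omega$, commuting invertible measure preserving maps $T_\kappa$ $(\kappa\in I)$ and $\tau_x$ $(x\in\R)$, and random paths $h_\kappa\in\cC_\kappa$ with the following properties. The images of the $h_\kappa$ under the group of the $T$'s generate the $\sigma$-algebra, and $\tau_x$ translates these paths. Moreover:

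\noindent{\rm (a)} For $\mu<\lambda$, the exchange of $(h_\mu,h_\lambda\circ T_\mu)$ is $(h_\lambda,h_\mu\circ T_\lambda)$.

\noindent{\rm (b)} For any $\kappa_1,\kappa_2,\dots$, the paths $h_{\kappa_1}$, $h_{\kappa_2}\circ T_{\kappa_1}$, $h_{\kappa_3}\circ T_{\kappa_1}T_{\kappa_2},\dots$ are independent Brownian motions with drifts $\kappa_1,\kappa_2,\dots$

\noindent{\rm (c)} A measure preserving involution $\iota$ conjugates $T_\kappa$ and $\tau_x$ to their inverses, and $h_\kappa(x)\circ\iota=-h_\kappa(-x)\circ T_\kappa^{-1}$.
\end{proposition}
\begin{proof}
Act on two neighboring entries of a tuple of paths by the exchange or its inverse, and by the identity if their slopes are equal. These involutions satisfy the braid relations (compare \cite{BBO}). This is clear if two of the three slopes coincide, so suppose that they are distinct. Put $L_a=e^a\pd_xe^{-a}$. Solving $L_{a_2}L_{a_1}f=F$ by quadratures shows that $L_{a_2}L_{a_1}=L_{a_2'}L_{a_1'}$. Thus exchanges do not alter the kernel $N$ of $L_{a_3}L_{a_2}L_{a_1}$. Bringing each slope $\kappa_i$ to the first place gives a basis of $N$ of the form $e^a$ with $a\in\cC_{\kappa_i}$. Letting $x\to\pm\infty$, we see that $N$ has only one such element for each $i$. So $N$ and the order of the slopes determine $a_1$, and then $L_{a_1}N$ determines $a_2$ and $a_3$ in the same way. This proves the braid relations.

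Hence the symmetric group acts on tuples, and permutations which fix the sequence of slopes act trivially. Take a finite box in $\bigoplus_I\Z$ and an increasing lattice path between its extreme corners. Put independent Brownian motions on its edges, with drift $\kappa$ in the direction $\kappa$. The action assigns a tuple to every other such path. The entry on an edge does not depend on the path, because two paths through that edge are connected by exchanges that do not involve it. By Lemma \ref{burke}, every increasing path carries independent Brownian motions. These laws are consistent, and Kolmogorov's theorem gives $\Omega$. The law is characterized by (a) and (b) at every site. It is therefore invariant under the lattice shifts $T_\kappa$, under $\tau_x$ and, in view of \eqref{exinv}, under $\iota$.
\end{proof}

Write $q_{\lambda\mu}=\pd_x(h_\lambda-h_\mu)>0$. By \eqref{ex},
\begin{equation}\label{perm}
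h_\lambda\circ T_\mu-h_\lambda=h_\mu\circ T_\lambda-h_\mu=\log\big(q_{\lambda\mu}/q_{\lambda\mu}(0)\big).
\end{equation}
In particular $w=h_\lambda+h_\mu+\log q_{\lambda\mu}$ is equal to $h_\mu+h_\lambda\circ T_\mu$ up to a constant. So its increments are those of a Brownian motion of variance $2$, and they are independent of $q_{\lambda\mu}$.

\section{Iterates of one B\"acklund transform}\label{s3}
Fix $\mu<\lambda$ in $I$ and put $\nu=\lambda-\mu$, $\theta=\lambda+\mu$, $q=q_{\lambda\mu}$. Let $k$ be a large integer, $K=k+\frac12$ and $T=T_{-K}$. Set
$$B(x)=h_{-K}(x)+Kx,\qquad g=q_{\mu,-K},\qquad g'=q_{\lambda,-K}=g+q,\qquad b=g'\circ T_\mu .$$
The images of $q,B,g,g',b$ under $T^{-j}$ are denoted by $q_j,B_j,g_j,g_j',b_j$. Define $h_{\mu,j}$ by $h_{\mu,0}=h_\mu$ and the first of the equations
\begin{equation}\label{OY}
h_{\mu,j-1}-h_{\mu,j}=\log(g_j/k),\qquad dh_{\mu,j}=(g_j-K)\,dx+dB_j .
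\end{equation}
By \eqref{perm}, $h_{\mu,j}-h_\mu\circ T^{-j}$ is constant in $x$, which gives the second equation. Define $h_{\lambda,j}$ likewise with $g'$, and let $D_j=h_{\lambda,j}-h_{\mu,j}$. Then
$$\pd_xD_j=q_j,\qquad \Delta_j:=D_{j-1}-D_j=\log(1+q_j/g_j).$$
By \eqref{perm}, $b=g'+\pd_x\log(q/g)$. Since $\pd_x\Delta_j=q_{j-1}-q_j$, this means that $b_jq_j=g_j'q_{j-1}$. We introduce
\begin{gather*}
M_j=g_j+b_{j+1},\qquad m_j=M_j-2K,\qquad z_j=(g_j-b_{j+1})/M_j,\qquad \sigma_j=2\tanh(\Delta_j/2),\\
s_j=\sigma_j+\sigma_{j+1},\qquad \zeta_j=\frac{\sigma_{j+1}-\sigma_j}{s_j},\qquad \pi_j=\frac{2K\sigma_j\sigma_{j+1}}{s_j},\qquad f_j=s_j\zeta_j^2 .
\end{gather*}
We have $q_j/\sigma_j=g_j+q_j/2$ and $q_j/\sigma_{j+1}=b_{j+1}-q_j/2$. Therefore
\begin{equation}\label{alg}
2Kq_j=\pi_jM_j,\qquad s_j=\frac{2\pi_j}K+f_j,\qquad g_j+g_j'=M_j(1+\zeta_j)=2M_j-\frac{2q_j}{\sigma_{j+1}} .
\end{equation}
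The $\sigma_j$ are $C^1$ in $x$. So $\log M_j$ has the same martingale part as $\log g_j$, namely $B_{j-1}-B_j$.

\begin{lemma}\label{law}
{\rm (a)} For fixed $x$ and $J$, the variables $q_J$, $g_j$, $b_j$ $(j\le J)$ are independent and Gamma distributed, with parameters $\nu$, $K+\mu$, $K+\lambda$. The $g_j'$ are independent as well.

\noindent{\rm (b)} The $B_j$ are independent Brownian motions in a filtration to which $q_j,g_j,b_j$ are adapted. The same holds, with the direction of $x$ reversed, for $B_j^*=B_j+\int_0^x(M_j-M_{j+1})$.

\noindent{\rm (c)} For fixed $x$, the $M_j$ are independent Gamma variables of parameter $2K+\theta$. They are independent of the $z_j$ and the $\sigma_j$.
\end{lemma}
\begin{proof}
Start from the site $j=J$, make $2J$ steps in the direction $-K$, and then one step in each of the directions $\mu$ and $\lambda$. Move $\mu$ to the first place, move $\lambda$ to the second place, and exchange these two. All these moves are of the form \eqref{ex}. Their functions $q$ are $g_j,b_j$ $(-J<j\le J)$ and $q_J$. By Lemma \ref{burke} and induction, after each move the values at $x$ of the functions met so far are independent of each other and of the increments before $x$ of the current tuple. This proves (a), the last assertion being the case of the slope $\lambda$.

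By \eqref{ex}, these values are functions of the increments before $x$ of the first tuple, which contains the $B_j$. By \eqref{exinv}, they are functions of the increments after $x$ of the last tuple, which contains the $B_j\circ T_\mu T_\lambda$. From \eqref{perm} and \eqref{OY} we get $d(B_j\circ T_\mu)=dB_{j-1}+(g_{j-1}-g_j)dx$. Using this twice gives $B_{j+2}\circ T_\mu T_\lambda=B_j^*$, and (b) follows.

Finally, $q_j/g_j=(b_{j+1}/g_j)(q_{j+1}/g'_{j+1})$. So the $\sigma_j$ with $j\le J$ are functions of $q_J/g_J$ and of the $z_j$ with $j<J$. The ratio of two independent Gamma variables is independent of their sum, which gives (c).
\end{proof}

It follows that $m=O(k^{1/2})$, $z=O(k^{-1/2})$, $\zeta=z+O(k^{-1})$, and that
$$\pi-q,\quad k\sigma-q,\quad K^2f-2Kqz^2\quad\text{are $O(k^{-1/2})$.}$$
Also $\E m=\theta$, $\E z=O(k^{-1})$, $K\E z^2\to\frac12$ and $K^2\E z^4\to\frac34$. Since $\log q_{j-1}-\log q_j=\log b_j-\log g_j'$, we have $q_j-q_{j'}=O((|j-j'|/k)^{1/2})$ for $|j-j'|\lesssim k$.

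The \emph{position} of $(j,x)$ is
$$(X,Y)=(x-j/k,\;x/2k).$$
For $\phi\in C_0^\infty(\R^2)$, let $\phi_j(x)=\phi(X,Y)$ and
$$\la F\ra_\phi=\frac1{2k^2}\sum_j\int\phi_j(x)F_j(x)\,dx .$$
We write $F\wto\cF$ if $\la F\ra_{\phi^k}\to\cF(\phi)$ in $L^2(\Omega)$ whenever $\phi^k\to\phi$ in $C_0^\infty$. We say that $F\to\cF$ \emph{pointwise} if $F_j(x)\to\cF(X,Y)$ in every $L^p$ whenever the position of $(j,x)$ tends to $(X,Y)$.

\begin{claim}\label{lln}
Let $r_j=O(1)$ be independent and identically distributed for each $x$, with $\E r_j\to\bar r$. Let $G=O(1)$ on bounded sets of positions, with $\|G_j-G_{j'}\|_p\to0$ there as $|j-j'|/k\to0$ and $k\to\infty$. Then $G(r-\bar r)\wto0$.
\end{claim}
\begin{proof}
For each $x$, freeze $\phi G$ on blocks of $\eps k$ sites and apply the law of large numbers in each block. Then let $\eps\to0$.
\end{proof}

In particular $K^2f-q\wto0$. The next lemma gives the gain coming from the integration in $x$. Let $\pd_i=M_i\,\pd/\pd M_i$, the $\sigma$'s being kept fixed.

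\begin{lemma}\label{fb}
Let $\chi_j(x)$ be polynomials in the $M_i(x)$ whose coefficients are $C^1$ functions of $x$ and of finitely many $\sigma_i(x)$. Suppose that they vanish outside a bounded set of $(j,x)$. Then
$$\Big\|\sum_j\int\big\{\chi_j(m_j-m_{j+1})-(\pd_j-\pd_{j+1})\chi_j\big\}dx\Big\|_2\le2\Big(\sum_j\int\E\chi_j^2\,dx\Big)^{1/2}.$$
\end{lemma}
\begin{proof}
The covariation of $\chi_j$ with $B_j$ is $-(\pd_j-\pd_{j+1})\chi_j\,dx$. Comparing Riemann sums, we see that the $j$-th integral is the backward It\^o integral of $\chi_j$ against $B_j^*$ minus its forward It\^o integral against $B_j$. Apply Lemma \ref{law}(b) and the It\^o isometry.
\end{proof}

Put $(a*F)_j=\sum_ia_iF_{j+i}$. Let $a$ be the difference of two probability vectors supported in $|i|\le\eps k$, and let $c_i=\sum_{l\le i}a_l$, so that $|c_i|\le1$. Let $\alpha$ be $\pi$ or $K^2f$, and let $G_j$ be a polynomial in the $M_i$. Lemma \ref{fb} with $\chi_l=\sum_jc_{l-j}\phi_j\alpha_jG_j$ gives
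\begin{equation}\label{repl}
\Big\|\Big\la\alpha_j\Big(G_j(a*m)_j-\sum_ia_i\pd_{j+i}G_j\Big)\Big\ra_\phi\Big\|_2\lesssim\frac{|\mathcal N|^{1/2}}k\sup_{l,x}\|\chi_l(x)\|_2 .
\end{equation}
Here $\mathcal N$ is a parallelogram containing the horizontal translates of the support of $\phi$ by at most $2\eps$. We let $\rho^\eps$ be the probability vector proportional to $\rho_\eps(i/k)$, and we write $F^\eps=\rho^\eps*F$.

Finally, let $\cY=q\,\pd_xw$, as an It\^o integral in $x$. It does not depend on $k$. Since $dw=dh_\mu+d(h_\lambda\circ T_\mu)$, its image under $T^{-j}$ is $\cY_j=q_j(m_{j-1}+\dot B_{j-1}+\dot B_j)$. With \eqref{alg} we obtain
\begin{equation}\label{id1}
2K(q_j-\pi_j)=\pi_jm_j=\cY_j-\pi_j(m_{j-1}-m_j)-\frac{\pi_jm_jm_{j-1}}{2K}-q_j(\dot B_{j-1}+\dot B_j).
\end{equation}

\section{The Miura transform of white noise}\label{s4}
In this section we recover the variable $y$ and the white noise from the iterates of $T$.

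\begin{lemma}\label{holder}
For positions in a bounded set,
$$h_{\mu,j}(x)-h_{\mu,j'}(x')=O(|X-X'|^{1/2}+|Y-Y'|^{1/5}+k^{-1/5}).$$
\end{lemma}
\begin{proof}
For $x=x'$ the left side is a sum of independent variables $\log(g_i/k)$. It is $O(|X-X'|^{1/2})$ and has bounded exponential moments. By \eqref{OY}, $\psi_j=e^{h_{\mu,j}}$ solves $d\psi_j=k(\psi_{j-1}-\psi_j)dx+\psi_jdB_j$. With $x=2kY$ and $X_j=x-j/k$, put
$$e^{\ell_\eps(X,Y)}=\frac1k\sum_j\rho_\eps(X_j-X)\psi_j(x),\qquad\chi_j=\rho_\eps(X_j-X)\psi_je^{-\ell_\eps}.$$
It\^o's formula gives
\begin{equation}\label{ito}
d\ell_\eps=A_\eps\,dY+\frac1k\sum_j\chi_j\,dB_j,\qquad A_\eps=\frac1k\sum_j\big(\tilde\rho(X_j-X)\psi_je^{-\ell_\eps}-\chi_j^2\big),
\end{equation}
where $\tilde\rho=2k\{k(\rho_\eps(\cdot-1/k)-\rho_\eps)+\rho_\eps'\}$ tends to $\rho_\eps''$. Let $k^{-2/5}\le\eps\le1$. Then $A_\eps=O(\eps^{-2})$ and $k^{-1}\sum\chi_j^2=O(\eps^{-1})$, and $\ell_\eps-h_{\mu,j}=O(\eps^{1/2})$ if $|X_j-X|\le\eps$. For $|Y-Y'|\le1$, the choice $\eps=\max(|Y-Y'|,1/k)^{2/5}$ proves the lemma.
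\end{proof}

By the lemma, $h_\mu(x)$ is a limit of sums of variables $\log(g_j(0)/k)$. So the $q_{\lambda\mu}$ and their images under the $T_\kappa$ generate the $\sigma$-algebra.

By the spectral theorem there is a unitary map $F\mapsto\hat F$ from $L^2(\Omega)$ onto $L^2(\Sigma)$, where $\Sigma$ is a finite measure space, under which all $T_\kappa$ and $\tau_x$ become multiplication operators. Let $e^{ix\xi}$ be the symbol of $\tau_x$.

\begin{lemma}\label{crit}
Let $V_k$ be measure preserving maps with symbols $e^{i\omega_k/N_k}$, where the integers $N_k$ tend to infinity and $\omega_k/N_k\to0$ in measure. Suppose that $\omega_k$ converges in measure on $\{\hat G\ne0\}$ for every $G=\int q_{\lambda\mu}\phi_1dx$ with $\phi_1\in C_0^\infty(\R)$. Then $\omega_k$ converges in measure on $\Sigma$ to some $\omega$, and $e^{it\omega}$ is the symbol of a measure preserving flow.
\end{lemma}
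\begin{proof}
Let $n_k/N_k\to t$. The $F$ for which $F\circ V_k^{n_k}$ converges in $L^2$ form a closed subspace. It is stable under the $T_\kappa$ and under bounded Lipschitz functions of several elements, and it contains every $G$. So it is all of $L^2$. Interlacing sequences shows that the limit depends only on $t$ and is continuous in $t$. The limits form a unitary group of multiplication operators $e^{it\omega}$. They respect products of functions, so they come from a measurable flow \cite{Ma}. The convergence is locally uniform in $t$, whence $N_k^{-1}\sum_{0\le n<N_k}e^{in(\omega_k-\omega)/N_k}\to1$ in measure. This forces $\omega_k\to\omega$.
\end{proof}

Let $e^{i\eta_k/2k^2}$, with $|\eta_k|\le2\pi k^2$, be the symbol of $U_k=\tau_{1/k}T^{-1}$.

\begin{proposition}\label{ytrans}
The functions $\eta_k$ converge in measure to some $\eta$. The symbols $e^{i(X\xi+Y\eta)}$ define a measure preserving action $\tau_{(X,Y)}$ of $\R^2$, and $\tau_xT^{-j}\to\tau_{(X,Y)}$ strongly when the position of $(j,x)$ tends to $(X,Y)$.
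\end{proposition}
\begin{proof}
By Lemma \ref{holder}, $F=h_\mu(x)$ satisfies
$$\lim_{\delta\to0}\limsup_{k\to\infty}\sup_{|n|\le\delta k^2}\|F\circ U_k^n-F\|_2=0 .$$
As in Lemma \ref{crit}, this extends to all $F\in L^2$. Averaging over $n$ shows that $\eta_k$ is bounded in measure.

The last three terms of \eqref{id1} tend to $0$ in the sense of $\wto$. For the first we use Lemma \ref{fb}, for the second we compute the variance given the $\sigma$'s, and for the third we use the It\^o isometry. We also have $\Delta_j+\Delta_{j+1}=s_j+O(k^{-3})$ and $K^2f-q\wto0$. So \eqref{alg} gives
\begin{equation}\label{second}
k^2\big(\Delta_j+\Delta_{j+1}-\tfrac2kq_j\big)+\cY_j\wto0,\qquad\pi m-\cY\wto0 .
\end{equation}
We test the first relation with
\begin{equation}\label{test}
\phi^k(X,Y)=-\int\phi_1'(x')\phi(X-x',Y-x'/2k)\,dx' .
\end{equation}
Let $G=\int q\phi_1dx$ and $G'=-\int\cY\phi_1'dx$. Since $\pd_x(\Delta_0+\Delta_1)=q\circ T-q\circ T^{-1}$, we get
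\begin{equation}\label{symb}
\Pi_k\Big\{2ik^2\Big(\sin\Big(\frac\xi k-\frac{\eta_k}{2k^2}\Big)-\frac\xi k\Big)\hat G+\hat G'\Big\}\to0\quad\text{in $L^2(\Sigma)$,}
\end{equation}
where $\Pi_k$ is the symbol of $(2k^2)^{-1}\sum_j\int\phi_j(x)\tau_xT^{-j}dx$. Put $\check\phi(\xi,\eta)=\int\phi\,e^{i(X\xi+Y\eta)}dXdY$. Because $\tau_xT^{-j}=\tau_XU_k^j$ and $j/2k^2=Y-X/2k$, we have $\Pi_k-\check\phi(\xi,\eta_k)\to0$ in measure. We can choose $\phi$ so that $\check\phi$ does not vanish on a given compact set. Hence $i\eta_k\hat G\to\hat G'$ in measure, and Lemma \ref{crit} applies.
\end{proof}

\begin{proposition}\label{she}
There is a white noise $u$ which generates the $\sigma$-algebra of $\Omega$, is translated by $\tau_{(X,Y)}$, and has the following properties.

\noindent{\rm (a)} If $G$ is adapted and converges pointwise to $\mathcal G$, then $2kG_j\dot B_j\wto\mathcal Gu$ in the It\^o sense.

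\noindent{\rm (b)} The $h_{\mu,j}$ converge pointwise to the function $h_\mu(x,y)$ of the introduction, and $\E h_\mu=\mu x+(\mu^2-\frac1{12})y$.

\noindent{\rm (c)} $u\circ T_\mu=u+2\pd_x^2h_\mu$.

\noindent{\rm (d)} Let $\mathring h_\mu=h_\mu-\E h_\mu$. Then $\mathring h_\mu(x-2\mu y,y)$ has the law of $\sh$, and so do $\sh(-x,y)$ and $-\sh(-x,-y)$.
\end{proposition}
\begin{proof}
Lemma \ref{holder} gives $h_{\mu,j}(x)-h_{\mu,j'}(x)=h_\mu((j'-j)/k)\circ\tau_xT^{-j'}+O(k^{-1/5})$. By Proposition \ref{ytrans}, differences of heights at equal $x$ converge. Hence so do $A_\eps$, $\chi_j$ and $\ell_\eps(X,Y)-\ell_\eps(X',Y)$.

Let $W^k(\phi)=k^{-1}\sum_j\int\phi_jdB_j$. Integrate \eqref{ito} over $Y\in[Y_1,Y_2]$ and against a function $\phi_1(X)$ of mean zero. The martingale term converges because all other terms do. It differs from $W^k(\phi_1\otimes\one_{[Y_1,Y_2]})$ by $O(\eps^{1/2})$, so the latter converges. These test functions are total in $L^2(\R^2)$, and $W^k(\phi)$ is Gaussian with limiting variance $2\|\phi\|_{L^2}^2$. Thus $W^k$ converges to a white noise $u$. By Lemma \ref{law}(b), the noise above a height $Y$ is independent of the noise and of the limits of adapted fields below $Y$. Approximating $G$ by step functions frozen at earlier times gives (a).

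Now \eqref{ito} shows that $\ell_\eps(X,Y)-\ell_\eps(X,0)$ converges, so $h_{\mu,j}$ converges pointwise to some $h_\mu$ with stationary increments. By Lemma \ref{holder} and Kolmogorov's criterion, $h_\mu$ is continuous and $h_\mu-\mu x=o(|x|)$ locally uniformly in $y$. Formula \eqref{ito} holds for any nonnegative test function in place of $\rho_\eps$. Passing to the limit, we see that $e^{h_\mu}$ is a weak It\^o solution of \eqref{heat}. Then $e^{-\mu x+\mu^2y}e^{h_\mu(x-2\mu y,y)}$ is a weak solution, of subexponential growth, for the sheared noise. Such a solution is the unique mild solution \cite[Theorems 2.1 and 2.2]{Sh}. On each line $y=y_0$, the increments of $h_\mu$ are those of a Brownian motion with drift $\mu$, independent of the noise above the line. Letting $y_0\to-\infty$ in the result of \cite{JRS}, we find that $(u,h_\mu)$ has the same law as the pair in the introduction. So $h_\mu$ is that function of $u$. Its mean follows from
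\begin{equation}\label{digamma}
\E\log g=\log(k+\mu)+\frac1{24(k+\mu)^2}+O(k^{-4}).
\end{equation}

Since $B_j\circ T_\mu-B_j-\log g_j$ is constant, an integration by parts in $W^k$ gives (c). So $T_\mu$ preserves the functions of $u$. We have $B_j(x)\circ\iota=-B_{1-j}(-x)$, hence $u\circ\iota=u(-\,\cdot)$. Therefore $T_\mu^{-1}=\iota T_\mu\iota$ also preserves the functions of $u$, and $u$ generates the $\sigma$-algebra. In (d), the first two statements follow from the invariance of white noise under shears and reflections. The third follows from $h_\mu(x,y)\circ\iota=-h_\mu(-x,-y)\circ T_\mu^{-1}$.
\end{proof}

In particular, the maps $T_\kappa$ do not depend on $I$, and we may add any real slope to $I$. The flow $\tau_x$ is ergodic, so $L^2(\{\xi=0\})$ consists of the constants. Every stationary random distribution $\cF$, continuous with values in $L^2(\Omega)$, has a density $\hat\cF$ on $\Sigma$ such that $\widehat{\cF(\phi)}=\check\phi\,\hat\cF$. On $\{\xi\ne0\}$ we put $\hat h_\kappa=\widehat{\pd_xh_\kappa}/i\xi$ and $\hat D=\hat h_\lambda-\hat h_\mu$. Then $\mathring h_\kappa(x,y)$ corresponds to $(e^{i(x\xi+y\eta)}-1)\hat h_\kappa$.

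\section{The KP-II flow}\label{s5}
We now push the expansion \eqref{second} one order further. We use the discrete height
$$\tilde w_j=h_{\lambda,j-1}+h_{\mu,j-1}+\log(k\Delta_j),$$
which converges pointwise to $w$. Since $g_jg_j'=(q_j/\sigma_j)^2(1-\sigma_j^2/4)$, we get from \eqref{OY} and \eqref{alg}
\begin{gather}
\tilde w_j-\tilde w_{j+1}=2\log\frac{M_j}{2k}+\log(1-\zeta_j^2)-\frac{\sigma_j^2}4+O(k^{-5/2}),\label{wj}\\
\begin{split}\label{wx}
\Delta_j\pd_x\tilde w_j={}&\sigma_j(M_{j-1}+M_j-2K)-q_{j-1}-q_j\\&+\sigma_j(m_{j-1}-m_j)+2\Delta_j\dot B_{j-1}+O(k^{-5/2}).
\end{split}
\end{gather}
The remainder in \eqref{wj} is a function of the $\sigma$'s.

We say that $F\to\pd_x\cF$ \emph{on lines} if $k^{-1}\sum_{j\le i<j'}F_i(x)\to\cF(X,Y)-\cF(X',Y)$ in every $L^p$ whenever the positions of $(j,x)$ and $(j',x)$ tend to $(X,Y)$ and $(X',Y)$. If in addition $G\to\mathcal G$ and $k(G_j-G_{j+1})\to\pd_x\mathcal G$ pointwise, then $GF\wto\mathcal G\pd_x\cF$ by summation by parts.

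By \eqref{wj}, $k(\tilde w_j-\tilde w_{j+1})-m_j=1-m_j^2/4k-kz_j^2+O(k^{-1/2})$, and the mean of this tends to zero. So $m\to\pd_xw$ on lines. It follows that $m^\eps\to\pd_xw_\eps$ pointwise, together with its difference quotients. Next, freeze $\pi$ on small blocks. As $\pi$ is independent of $m$, this shows that $\pi m\to q\,\pd_xw$ on lines. On the other hand, summation by parts gives $k^2(\Delta_j+\Delta_{j+1}-2q_j/k)\wto-\pd_yD$. By \eqref{second},
\begin{equation}\label{Dy}
\pd_yD=q\,\pd_xw .
\end{equation}

We will use the following remark repeatedly. If $\limsup_k\|F_k-G_\eps\|_2\to0$ as $\eps\to0$, then $F_k$ and $G_\eps$ converge to a common limit.

\begin{lemma}\label{limits}
The limits $\cA=\lim_{\eps\to0}q\,\pd_x^2w_\eps$ and $\cQ=\lim_{\eps\to0}(\pd_xw_\eps\,\pd_yD-2\rho_\eps(0)q)$ exist, and
\begin{gather}
k\pi_j(m_{j-1}-m_j)\wto\cA,\qquad k^2\sigma_j(m_{j-1}-m_j)\wto\cA,\label{l1}\\
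\pi_jm_jm_{j-1}\wto\cQ,\qquad\pi m^2-2Kq\wto\cQ,\qquad K^2fm\wto\pd_yD,\label{l2}\\
\pi m^3/K\wto6\pd_yD+4q,\qquad\pi m^4/K^2\wto12q,\qquad K^2q\zeta^4\wto\tfrac34q.\label{l3}
\end{gather}
\end{lemma}
\begin{proof}
Let $\alpha$ be $\pi$ or $k\sigma$. By Lemma \ref{fb}, replacing $\phi\alpha$ by $(\phi\alpha)^\eps$ changes $\la k\alpha_j(m_{j-1}-m_j)\ra_\phi$ by at most $C\eps^{1/2}$ in $L^2$. This replacement is the same as replacing $m$ by $m^\eps$, after which the limit is $q\pd_x^2w_\eps$. This proves \eqref{l1}.

Apply \eqref{repl} with $\alpha=\pi$, $G=m$ and $a=\delta_{-1}-\rho^\eps$ or $a=\delta_0-\rho^\eps$. By Lemma \ref{law}(c), $\|\chi_l\|_2\lesssim\eps^{1/2}k$. So the averages of
$$\pi_jm_jm_{j-1}-\pi_jm_jm_j^\eps+2K\rho^\eps_0q_j\quad\text{and}\quad\pi m^2-2Kq-\pi mm^\eps+2K\rho_0^\eps q$$
are at most $C\eps^{1/2}$ in $L^2$. Since $\pi mm^\eps\wto\pd_xw_\eps\pd_yD$ and $K\rho_0^\eps\to\rho_\eps(0)$, we get the first two limits in \eqref{l2}. For the third, take $\alpha=K^2f$, $G=1$ and $a=\delta_0-\rho^\eps$. The error is at most $C\eps$, and $K^2fm^\eps\wto q\pd_xw_\eps$ by Claim \ref{lln}.

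Now take $\alpha=\pi$, $G=m^2/K-2$ and $a=\delta_0-\rho^\eps$. Then $\|\chi_l\|_2\lesssim k^{1/2}$, and $\pi Gm^\eps\wto0$ by Claim \ref{lln}. So $\pi(Gm-2Mm/K)\wto0$, that is, $\pi m^3/K-6\pi m-2\pi m^2/K\wto0$. This gives the first limit in \eqref{l3}. The other two follow from Claim \ref{lln}.
\end{proof}

Put $\phi^+=\phi(\cdot-1/k,\cdot)$ and $\bar\phi=(\phi+\phi^+)/2$, so that $\phi^+_j=\phi_{j+1}$. The term $f$ in \eqref{alg} does not involve the $M_i$, so Lemma \ref{fb} says nothing about it. We compute it from a discrete Jacobian of $D$ and $w$.

\begin{lemma}\label{jac}
The limit $\cP(\phi)=\lim_{\eps\to0}\int w_\eps(\pd_x\phi\,\pd_yD-\pd_y\phi\,\pd_xD)$ exists, and
$$k^2\big\{\la\Delta\,\pd_x\tilde w\ra_\phi-\la q_j(\tilde w_j-\tilde w_{j+1})\ra_{\bar\phi}\big\}\to\tfrac12\cP(\phi).$$
The same holds if $\phi$ is replaced on the left by $\phi^k\to\phi$.
\end{lemma}
\begin{proof}
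Let $\bar w_j=(\tilde w_j+\tilde w_{j+1})/2$. Integrating by parts in $x$ and using $\pd_x\Delta_j=q_{j-1}-q_j$, we find that the left side is equal to
$$-k^2\la\Delta\tilde w\ra_{\phi_X}-\tfrac12\la k\Delta\tilde w\ra_{\phi_Y}-k^2\la q\bar w\ra_{\phi^+-\phi}.$$
The middle term tends to $-\frac12\int wq\,\pd_y\phi$. In the last term, $\phi^+-\phi=-k^{-1}\overline{\phi_X}+O(k^{-3})$. In the first, we may replace $\phi_X$ by $\overline{\phi_X}$ and $\Delta_j\tilde w_j$ by its mean over $j$ and $j+1$, at the cost $O(k^{-1})$. This mean is $\frac12s\bar w-\frac12k^{-2}qzm+O(k^{-5/2})$, and $qzm\wto0$ by Claim \ref{lln}. So the first and the last term add up to $\la k^2(q/k-s/2)\bar w\ra_{\overline{\phi_X}}+o(1)$. By \eqref{alg},
$$k^2(q/k-s/2)=\tfrac12\pi m+\tfrac12(q-K^2f)+O(k^{-1/2}),$$
and $(q-K^2f)\bar w\wto0$. It remains to treat $\pi m\bar w$.

Since $\rho$ is even, $\bar w_j-\bar w_j^\eps=\sum_{|i|\le\eps k}c_i(\tilde w_{j+i}-\tilde w_{j+i+1})$ with $c_{-i}=-c_i$ and $|c_i|\le1$. By \eqref{wj}, this is a function of the $\sigma$'s of size $O(\eps)$ plus a centered sum of the independent variables $\log M_{j+i}$ with $i\ne0$. Computing the variance given the $\sigma$'s, we find that $k^{-1}\sum_j\phi_j\pi_jm_j(\bar w_j-\bar w_j^\eps)$ is at most $C\eps^{1/2}$ in $L^2$ for each $x$. The same holds for any other test function. Finally, $\pi m\bar w^\eps\wto w_\eps\pd_yD$.
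\end{proof}

By definition, the limit of $\cJ_\eps$ exists, does not depend on $\rho$, and is
\begin{equation}\label{J}
\cJ=2(\cP+2\cQ+\cA+qu)+\tfrac13q .
\end{equation}

\begin{lemma}\label{third}
If $\phi^k\to\phi$ in $C_0^\infty$, then
$$k^3\Big\la\Delta_j+\Delta_{j+1}-\frac2kq_j+\frac1{k^2}\cY_j\Big\ra_{\overline{\phi^k}}\to\Big(\frac16\cJ+\frac13\pd_x^2q-\frac16q\Big)(\phi)\quad\text{in $L^2(\Omega)$.}$$
\end{lemma}
\begin{proof}
We write $\phi$ for $\phi^k$, and $\approx$ for convergence against the weights $\bar\phi$. Insert \eqref{wx} into Lemma \ref{jac}. The second line of \eqref{wx} contributes $\cA+qu$. The average of the first line is
$$\la s(M-K)-2q\ra_{\bar\phi}+\tfrac12\la(K+m_j)(\sigma_{j+1}-\sigma_j)\ra_{\phi^+-\phi}.$$
We have $km_j(\sigma_{j+1}-\sigma_j)\wto0$ and $kK(\sigma_{j+1}-\sigma_j)\wto-\pd_xq$. So the last average contributes $-\frac12\pd_x^2q$. Therefore
\begin{equation}\label{Z}
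K^2\big\{s_j(M_j-K)-2q_j-q_j(\tilde w_j-\tilde w_{j+1})\big\}\approx\tfrac12\cP+\tfrac12\pd_x^2q-\cA-qu .
\end{equation}
To expand the left side we use \eqref{wj} and, up to $O(k^{-5/2})$,
\begin{gather*}
s(M-K)=4q-2\pi+f(K+m),\qquad-q\log(1-\zeta^2)=\tfrac14f(2K+m)-\tfrac12q\zeta^4,\\
2q-2\pi-2q\log\frac M{2K}=-\frac\pi K\Big(\frac{m^2}{4K}-\frac{m^3}{24K^2}+\frac{m^4}{96K^3}\Big),\qquad2\log\frac Kk=\frac1K+\frac1{4K^2}.
\end{gather*}
Up to $O(k^{-1/2})$, the left side of \eqref{Z} is thus
$$\frac32K(K^2f-q)+\frac54K^2fm-\frac12K^2q\zeta^4-\frac{\pi m^2-2Kq}4+\frac{\pi m^3}{24K}-\frac{\pi m^4}{96K^2}-\frac q4+\frac{q^3}4 .$$
Lemma \ref{limits} now gives
$$K(K^2f-q)\approx\tfrac13\cP+\tfrac16\cQ-\tfrac23\cA-\tfrac23qu-\pd_yD+\tfrac13\pd_x^2q-\tfrac16q^3+\tfrac7{18}q .$$
By \eqref{id1} and Lemma \ref{limits},
$$K\{\cY-2K(q-\pi)\}\approx\cA+\tfrac12\cQ+qu .$$
By \eqref{alg}, the sum of the two left sides is $K^3\{s-(2K^{-1}+K^{-2})q+K^{-2}\cY\}$. To conclude, use \eqref{J}, $\cY\wto\pd_yD$ and
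$$\Delta_j+\Delta_{j+1}=s_j+\frac{q_j^3}{6K^3}+O(k^{-7/2}),\quad\frac2k=\frac2K+\frac1{K^2}+\frac1{2K^3}+O(k^{-4}),\quad\frac1{k^2}=\frac1{K^2}+\frac1{K^3}+O(k^{-4}).$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
Apply Lemma \ref{third} to the test functions \eqref{test}, as in \eqref{symb}. We now know that $\hat G'=i\eta\hat G$, $\eta_k\to\eta$ and $\Pi_k\to\check\phi(\xi,\eta)$. Also
$$k^3\Big\{2\sin\Big(\frac\xi k-\frac{\eta_k}{2k^2}\Big)-\frac{2\xi}k+\frac\eta{k^2}\Big\}=k(\eta-\eta_k)-\frac{\xi^3}3+o(1)\quad\text{in measure.}$$
Hence $ik(\eta-\eta_k)\hat q\to\frac16i\xi(\hat\cJ-\hat q)$ in measure. For $\omega_k=6k(\eta_k-\eta)-\xi$, this reads $\omega_k\hat q\to-\xi\hat\cJ$. Now $e^{i\omega_k/12k^3}$ is the symbol of
$$V_k=T^{-1}\tau_{(1/k-1/12k^3,\;-1/2k^2)},$$
which does not depend on $\lambda$ and $\mu$. By Lemma \ref{crit}, the maps $V_k^{[12k^3t]}$ converge to a measure preserving flow $\Phi_t$. Its symbol $e^{it\omega}$ satisfies
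\begin{equation}\label{gen}
i\omega\hat D=-\hat\cJ\qquad\text{on $\{\xi\ne0\}$, for all $\lambda>\mu$.}
\end{equation}
This is the asserted equation when $\int\phi=0$, since then $\E\cJ(\phi)=0$. Imposing it for one $\phi$ of integral one fixes the additive constant in $D(t)$.
\end{proof}

Taking expectations in Lemma \ref{third} and using \eqref{digamma}, we get $\E\cJ=4(\lambda^3-\mu^3)$. So $\mathring D=D-\E D$ satisfies
\begin{equation}\label{Dt}
\E D(t,x,y)=\nu x+\nu\theta y-4(\lambda^3-\mu^3)t,\qquad\widehat{\mathring D(t,x,y)}=(e^{i(t\omega+x\xi+y\eta)}-1)\hat D .
\end{equation}

\section{The flow at large scales}\label{s6}
In this section $\|\cdot\|$ is the norm of $L^2(\{\xi\ne0\})$, and $\la t\ra=1+|t|$. We use two bounds of \cite{BQS}. For large $y$, one has $\|\sh(0,y)\|_2\lesssim y^{1/3}$. Moreover, the covariance of $\pd_x\sh(\cdot,y)$ with $\pd_x\sh(\cdot,0)$ is a symmetric probability measure $\mathsf S(y,dx)$ such that $\int x^2\mathsf S(y,dx)\lesssim y^{4/3}$.

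\begin{lemma}\label{kpz}
For $\kappa\in\R$, $R>0$ and $0<H\lesssim1$,
\begin{gather}
\|\one_{|\xi|\le1/R}\,\xi\hat h_\kappa\|\lesssim R^{-1/2},\qquad\|\one_{|\xi|\ge1/R}\,\hat h_\kappa\|\lesssim R^{1/2},\label{k1}\\
\|\mathring h_\kappa(x,y)\|_2\lesssim|x+2\kappa y|^{1/2}+\la y\ra^{1/3},\label{k2}\\
\|\one_{|\xi|\le1/R,\;|\eta-2\kappa\xi|\ge H}\,\hat h_\kappa\|\lesssim R^{-1/2}H^{-2/3}.\label{k3}
\end{gather}
\end{lemma}
\begin{proof}
By Proposition \ref{she}(d) we may take $\kappa=0$. Since $\sh(\cdot,y)$ has Brownian increments, \eqref{k1} and \eqref{k2} follow. The spectral measure of $\pd_x\sh$ is $(2\pi)^{-1}d\xi\,P_\xi(d\eta)$, where each $P_\xi$ is a probability measure. For large $y$,
$$\int(1-\cos\eta y)P_\xi(d\eta)=\int(1-\cos\xi x)\mathsf S(y,dx)\lesssim\xi^2y^{4/3}.$$
Averaging over $y\in[C/H,2C/H]$ gives $P_\xi(|\eta|\ge H)\lesssim\xi^2H^{-4/3}$. Divide by $\xi^2$ and integrate over $|\xi|\le1/R$.
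\end{proof}

Let $a_\kappa=12\kappa\eta-12\kappa^2\xi$. The next lemma says that $\omega$ is close to $-a_\lambda$ at low frequencies. It is essential that the bound improves when the two slopes are close.

\begin{lemma}\label{key}
Let $\lambda,\mu$ lie in a bounded set, let $R\ge1$ and suppose that $\nu=\lambda-\mu\ge R^{-1/2}$. Put $\Xi=\{|\xi|\le1/R,\ |\eta-2\lambda\xi|\le4\nu/R\}$. For every $\delta>0$,
$$\|\one_\Xi(\omega+a_\lambda)\hat D\|\le C_\delta R^\delta\nu^{3/2}R^{-1/2}.$$
\end{lemma}
\begin{proof}
Put $S=R/\nu$ and $\phi=(RS)^{-1}\phi_0((x+2\lambda y)/R,\,y/S)$. We choose $\phi_0$ so that $|\check\phi|\ge\frac12$ on $\Xi$. Let $\mathring w=w-\theta x-(\lambda^2+\mu^2-\frac16)y$ and $\mathring m=m-\theta$. Let $\mathring\cP$ be $\cP$ with $\mathring w$ in place of $w$, and let $\mathring\cQ$ be the limit of $\pi_j\mathring m_j\mathring m_{j-1}$. Then
$$\cP=\mathring\cP+(\lambda^2+\mu^2-\tfrac16)q-\theta\pd_yD,\qquad\cQ=\mathring\cQ+2\theta\pd_yD-\theta^2q .$$
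So \eqref{J} and \eqref{Dy} give
$$\cJ-12\lambda\pd_yD+12\lambda^2\pd_xD=-6\nu q\,\pd_x\mathring w+4\nu^2q+2(qu+\cA+2\mathring\cQ+\mathring\cP).$$
By \eqref{gen}, it suffices to bound the standard deviation of each term on the right, tested with $\phi$. Note that $R^{-1/2}\le\nu\lesssim1$.

We have $\|q\|_2^2\lesssim\nu$. Also $\int_0^rq-\nu r$ is a difference of two Brownian motions, so
\begin{equation}\label{q1}
\int_0^rq\,dx=O(\nu r+r^{1/2}).
\end{equation}
By \eqref{ex}, $dq=q(\nu+1-q)dx+\sqrt2\,q\,d\beta$ for a Brownian motion $\beta$. Hence $Z=\int_0^{CR}q^2dx$ satisfies $\|Z\|_p\lesssim\nu R+\|Z\|_p^{1/2}$, and
\begin{equation}\label{q2}
\int_0^{CR}q^2\,dx=O(\nu R).
\end{equation}
These bounds are uniform in $\nu$.

\smallskip
\noindent\emph{The first four terms.} Working on each line, we find that $\nu q\pd_x\mathring w$ contributes $\nu^{3/2}R^{-1/2}$ and that $\nu^2q$ contributes $\nu^2R^{-1/2}$. By the It\^o isometry and by Lemma \ref{fb}, $qu$ and $\cA$ contribute $\|q\|_2\|\phi\|_{L^2}\lesssim\nu/R$.

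\smallskip
\noindent\emph{The term $\mathring\cQ$.} For probability vectors $p$ and $p'$, put
$$Q[p,p']_j=\pi_j\Big((p*\mathring m)_j(p'*\mathring m)_j-\sum_ip_ip_i'M_{j+i}\Big).$$
Then $Q[\delta_0,\delta_{-1}]\wto\mathring\cQ$. Changing one argument at a time, we pass through
$$(\delta_0,\delta_{-1}),\ (\delta_0,\rho^1),\ (\rho^1,\rho^1),\ (\rho^1,\rho^2),\ (\rho^2,\rho^2),\ \dots,\ (\rho^{R'},\rho^{R'}),$$
where $R'\sim R$ is dyadic. Each step is estimated by \eqref{repl}, with $G=p*\mathring m$ for the unchanged vector $p$. We let $k\to\infty$ with $\nu$ and $R$ fixed. In the first two steps, $\|\chi_l\|_2\lesssim k\|\phi\|_\infty\|q\|_2$, so they cost $\nu/R$. In a step at the scale $r$, we have $p_i\lesssim(rk)^{-1}$. Lemma \ref{law}(c) and \eqref{q1} give
$$\E\chi_l^2=(2K+\theta)\sum_i\E\Big(\sum_jc_{l-j}\phi_j\pi_jp_{i-j}\Big)^2\lesssim k^2r\|\phi\|_\infty^2\Big(\nu^2+\frac1r\Big).$$
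This step therefore costs $(\nu^2r+1)^{1/2}(RS)^{-1/2}\lesssim\nu^{3/2}R^{-1/2}$. There are at most $C\log(2R)$ steps. The last field tends to $q((\pd_x\mathring w_{R'})^2-2\|\rho_{R'}\|_{L^2}^2)$. On each line its second factor is $O(1/R)$ and independent of $q$, so it contributes $\nu/R$ by \eqref{q1}.

\smallskip
\noindent\emph{The term $\mathring\cP$.} By \eqref{Dy}, $\mathring\cP(\phi)$ is the limit of $\int\mathring w_\eps\Gamma\,dxdy$, where
$$\Gamma=q\big\{\pd_x\phi\,(\pd_x\mathring w-\nu)-(\pd_y-2\lambda\pd_x)\phi\big\}.$$
The integral of $\Gamma$ vanishes, so we may subtract $\mathring w(0,0)$ from $\mathring w_\eps$. We have $|\pd_x\phi|\lesssim R^{-2}S^{-1}$ and $|(\pd_y-2\lambda\pd_x)\phi|\lesssim\nu R^{-2}S^{-1}$. By \eqref{q1} and \eqref{q2}, on each line,
$$\int\Gamma\,dx=O\big(R^{-2}S^{-1}((\nu R)^{1/2}+\nu^2R)\big).$$
Let $n(y)=\mathring w(-2\lambda y,y)-\mathring w(0,0)$, with $|y|\lesssim S$. Since $\log q=O(1/\nu)$, \eqref{k2} gives
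$$\|n(y)\|_2\lesssim(\nu S)^{1/2}+S^{1/3}+\nu^{-1}\lesssim R^{1/2}.$$
By Lemma \ref{holder} and stationarity, $n(y)=O(R^2)$. Interpolating, we get $\|n(y)\|_p\lesssim R^{1/2+\delta}$ for some $p>2$. So $\int n\Gamma\,dxdy$ is bounded in $L^2$ by $R^\delta(\nu^{1/2}R^{-1}+\nu^2R^{-1/2})$.

It remains to replace $\mathring w_\eps$ by $\mathring w_\eps(x,y)-\mathring w(-2\lambda y,y)$. Given $q(\cdot,y)$, the integral over $x$ is then a polynomial of degree two in the white noise $\pd_x\mathring w(\cdot,y)$. Its linear part is bounded as above. Its quadratic part has variance at most $CR\int q^2(\pd_x\phi)^2dx$ and mean at most $C\int q|\pd_x\phi|dx$. After integration in $y$, these give $\nu^{1/2}R^{-1}$ and $\nu/R$.

All the bounds that we have found are at most $C_\delta R^\delta\nu^{3/2}R^{-1/2}$.
\end{proof}

\begin{proposition}\label{transport}
Let $\lambda>\mu$ and $\alpha>2/7$. For all $(t,x,y)$,
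$$\big\|\mathring D(t,x,y)-\mathring h_\lambda(x+12\lambda^2t,y-12\lambda t)+\mathring h_\mu(x+12\mu^2t,y-12\mu t)\big\|_2\le C\la t\ra^\alpha .$$
\end{proposition}
\begin{proof}
By \eqref{Dt}, the left side is $\|e_\lambda-e_\mu\|$, where $e_\kappa=(e^{it\omega}-e^{-ita_\kappa})\hat h_\kappa$. Let $\Lambda=C_0\la t\ra^{2/7}$, with $C_0$ large and such that $\Lambda$ is a power of two. We split $\Sigma$ according to the size of $\xi$.

On $\{|\xi|\ge\Lambda^{-2}\}$, \eqref{k1} gives the bound $C\Lambda$.

Next, let $\kappa\in\{\lambda,\mu\}$ and consider a shell $1/2R<|\xi|\le1/R$, where $R\in[\Lambda^2,\Lambda^6]$ is dyadic. Choose an auxiliary slope $\kappa'=\kappa-\nu'\in I$ with
$$R^{1/4}\Lambda^{-3/2}\le\nu'\le2R^{1/4}\Lambda^{-3/2}.$$
Then $R^{-1/2}\le\nu'\le2$. Let $\Xi'$ be the part of the shell where $|\eta-2\kappa\xi|\le\nu'/2R$. On the rest of the shell, \eqref{k3} bounds $\hat h_\kappa$ in norm by $CR^{1/6}\nu'^{-2/3}\lesssim\Lambda$. On $\Xi'$ we have $|\eta-2\kappa'\xi|\ge\nu'/2R$, so $\|\one_{\Xi'}\hat h_{\kappa'}\|\lesssim\Lambda$ for the same reason. Lemma \ref{key} for the pair $(\kappa,\kappa')$ now gives
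\begin{align*}
\|\one_{\Xi'}e_\kappa\|&\le2\|\one_{\Xi'}\hat h_{\kappa'}\|+|t|\,\|\one_{\Xi'}(\omega+a_\kappa)(\hat h_\kappa-\hat h_{\kappa'})\|\\
&\lesssim\Lambda+|t|R^{\delta-1/8}\Lambda^{-9/4}\lesssim\Lambda^{1+2\delta}.
\end{align*}
There are at most $C\log\Lambda$ shells.

Finally, let $|\xi|\le1/R$ with $R=\Lambda^6$, and let $\Xi$ be the set of Lemma \ref{key} for the pair $(\lambda,\mu)$. Outside $\Xi$, both $|\eta-2\lambda\xi|$ and $|\eta-2\mu\xi|$ are at least $2\nu/R$. So \eqref{k3} gives the bound $CR^{1/6}=C\Lambda$ there. On $\Xi$,
$$|e_\lambda-e_\mu|\le|t|\,|(\omega+a_\lambda)\hat D|+C|t|\,(|\xi|+|\eta-2\mu\xi|)\,|\hat h_\mu| .$$
By Lemma \ref{key}, \eqref{k1} and a dyadic summation of \eqref{k3}, the norm of this is at most $C|t|R^{\delta-1/2}\lesssim\Lambda$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We take $\lambda=-\mu=\sqrt{c/2}$. For each $(t,y)$, $D(t,\cdot,y)$ is an increasing $C^1$ bijection of $\R$, so the crest is well defined.

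\begin{proof}[Proof of Theorem \ref{main}]
Fix $(t,y)$. For a random variable $F\ge0$, write $F_x=F\circ\tau_{(x,y)}\Phi_t$. Define $Z(x)$ by $D(t,Z(x),y)=D(0,x,0)$. Then $Z(0)=\gamma(t,y)$, the process $Z(x)-x$ is stationary, and $q(0,x,0)\,dx=q(t,Z,y)\,dZ$. Let $q_*=q(0,0,0)$, and let $\chi\ge0$ have integral one. By stationarity and a change of variables,
\begin{align*}
\E\big[q_*F_{Z(0)}\big]&=\E\int\chi(x)q(0,x,0)F_{Z(x)}\,dx=\E\int\chi(Z^{-1}(x))(q_*F)_x\,dx\\
&=\int\E\big[\chi(x+Z^{-1}(0))(q_*F)_0\big]dx=\E[q_*F].
\end{align*}
Since $D(t,\gamma,y)=0$, the field $u^\sharp(t,\gamma+\cdot\,,y+\cdot)$ is $u^\sharp(0)\circ\tau_{(\gamma,y)}\Phi_t$. This proves (i).

For (ii), put
$$\sh_+(X,Y)=-\mathring h_\lambda(2\lambda Y-X,-Y),\qquad\sh_-(X,Y)=\mathring h_{-\lambda}(2\lambda Y-X,Y).$$
By Proposition \ref{she}(d), both have the law of $\sh$. Let $N=\mathring D(t,2ct,y)$ and note that $2c=4\lambda^2$. Proposition \ref{transport} says that
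\begin{equation}\label{N}
\Big\|N+\sum_\pm\sh_\pm\big(2\lambda(4\lambda t\mp y),12\lambda t\mp y\big)\Big\|_2\lesssim\la t\ra^\alpha .
\end{equation}
With \eqref{k2}, this gives $\|N\|_2\lesssim(1+|t|+|y|)^{1/2}$. The process $\beta(r)=\mathring D(t,2ct+r,y)-N$ is a difference of two Brownian motions. Hence $|\beta(r)|\le G\la r\ra^{4/7}$, with $G=O(1)$ uniformly in $(t,y)$. By \eqref{Dt}, $r=\gamma(t,y)-2ct$ solves
$$N+2\lambda r+\beta(r)=0 .$$
Therefore $|r|\lesssim1+|N|+G^{7/3}$, and H\"older's inequality gives
$$\|2\lambda r+N\|_2\lesssim1+\|N\|_2^{4/7}\lesssim(1+|t|+|y|)^{2/7}.$$
Together with \eqref{N}, this proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We treat the upper sign, the other one being symmetric. Apply Theorem \ref{main} with $\alpha<1/3$. The first mode is $\sh_+(2\lambda L^{2/3}y,8\lambda Lt+L^{2/3}y)$. By \eqref{k2}, dropping $L^{2/3}y$ from its second argument costs $CL^{2/9}$. The second mode is
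$$\sh_-(16\lambda^2Lt-2\lambda L^{2/3}y,\;16\lambda Lt-L^{2/3}y).$$
In the spectral variables of $\sh$, its integral against $\phi$ is given by a multiplier bounded by
$$C\min\big(1,L^{2/3}(|\xi|+|\eta|)\big)\,\min\big(1,(L|\lambda\xi+\eta|)^{-1}\big).$$
Here we used that $\int\phi\,dy=0$. Where $|\eta|\ge\lambda|\xi|/2$, this is at most $C\min(1,L^{2/3}|\eta|)$. Averaging \eqref{k2} over $|y|\le L^{2/3}$ shows that this region contributes $CL^{2/9}$. Elsewhere the multiplier is at most $CL^{-1/3}\min(1,L|\xi|)$, which contributes $CL^{1/6}$ by \eqref{k1}. All these errors are $o(L^{1/3})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} A.~Aggarwal and M.~Nicoletti, {\it Fluctuations for the Toda lattice}, arXiv:2604.14346.
\bibitem{BQS} M.~Bal\'azs, J.~Quastel and T.~Sepp\"al\"ainen, {\it Fluctuation exponent of the KPZ/stochastic Burgers equation}, J. Amer. Math. Soc. 24 (2011), 683--708.
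\bibitem{vB} H.~van Beijeren, {\it Exact results for anomalous transport in one-dimensional Hamiltonian systems}, Phys. Rev. Lett. 108 (2012), 180601.
\bibitem{BBO} P.~Biane, P.~Bougerol and N.~O'Connell, {\it Littelmann paths and Brownian paths}, Duke Math. J. 130 (2005), 127--167.
\bibitem{BCFV} A.~Borodin, I.~Corwin, P.~Ferrari and B.~Vet\H o, {\it Height fluctuations for the stationary KPZ equation}, Math. Phys. Anal. Geom. 18 (2015), 20.
\bibitem{Bo} J.~Bourgain, {\it On the Cauchy problem for the Kadomtsev-Petviashvili equation}, GAFA 3 (1993), 315--341.
\bibitem{DR} A.~Dunlap and L.~Ryzhik, {\it Viscous shock solutions to the stochastic Burgers equation}, arXiv:2009.04369.
\bibitem{DS} A.~Dunlap and E.~Sorensen, {\it Viscous shock fluctuations in KPZ}, preprint (2024).
\bibitem{GJ} P.~Gon\c calves and M.~Jara, {\it Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014), 597--644.
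\bibitem{GRSS} S.~Groathouse, F.~Rassoul-Agha, T.~Sepp\"al\"ainen and E.~Sorensen, {\it Jointly invariant measures for the Kardar-Parisi-Zhang equation}, Ann. Probab. 53 (2025).
\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen, {\it Ergodicity and synchronization of the Kardar-Parisi-Zhang equation}, arXiv:2211.06779.
\bibitem{JM} M.~Jara and G.~Moreno Flores, {\it Stationary directed polymers and energy solutions of the Burgers equation}, Stochastic Process. Appl. 130 (2020), 5973--5998.
\bibitem{KP} B.~B.~Kadomtsev and V.~I.~Petviashvili, {\it On the stability of solitary waves in weakly dispersive media}, Sov. Phys. Dokl. 15 (1970), 539--541.
\bibitem{KMV} R.~Killip, J.~Murphy and M.~Visan, {\it Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020), 203--282.
\bibitem{LZ} T.~Lyons and W.~Zheng, {\it A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.
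\bibitem{Ma} G.~W.~Mackey, {\it Point realizations of transformation groups}, Illinois J. Math. 6 (1962), 327--335.
\bibitem{Mw} T.~Miwa, {\it On Hirota's difference equations}, Proc. Japan Acad. Ser. A 58 (1982), 9--12.
\bibitem{Mi1} T.~Mizumachi, {\it Stability of line solitons for the KP-II equation in $\R^2$}, Mem. Amer. Math. Soc. 238 (2015), no. 1125.
\bibitem{Mi2} T.~Mizumachi, {\it Stability of line solitons for the KP-II equation in $\R^2$, II}, arXiv:1512.08334.
\bibitem{MT} T.~Mizumachi and N.~Tzvetkov, {\it Stability of the line soliton of the KP-II equation under periodic transverse perturbations}, Math. Ann. 352 (2012), 659--690.
\bibitem{MST} L.~Molinet, J.-C.~Saut and N.~Tzvetkov, {\it Global well-posedness for the KP-II equation on the background of a non-localized solution}, Ann. IHP Analyse Non Lin\'eaire 28 (2011), 653--676.
\bibitem{OW} N.~O'Connell and J.~Warren, {\it A multi-layer extension of the stochastic heat equation}, Comm. Math. Phys. 341 (2016), 1--33.
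\bibitem{OY} N.~O'Connell and M.~Yor, {\it Brownian analogues of Burke's theorem}, Stochastic Process. Appl. 96 (2001), 285--304.
\bibitem{Po} L.~Pompili, {\it On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$}, arXiv:2412.12530.
\bibitem{QR} J.~Quastel and D.~Remenik, {\it KP governs random growth off a 1-dimensional substrate}, Forum Math. Pi 10 (2022), e10.
\bibitem{QS} J.~Quastel and S.~Sarkar, {\it Convergence of exclusion processes and the KPZ equation to the KPZ fixed point}, J. Amer. Math. Soc. 36 (2023), 251--289.
\bibitem{QV} J.~Quastel and B.~Valk\'o, {\it KdV preserves white noise}, Comm. Math. Phys. 277 (2008), 707--714.
\bibitem{Sh} T.~Shiga, {\it Two contrasting properties of solutions for one-dimensional stochastic partial differential equations}, Canad. J. Math. 46 (1994), 415--437.
\bibitem{Sp} H.~Spohn, {\it Nonlinear fluctuating hydrodynamics for anharmonic chains}, J. Stat. Phys. 154 (2014), 1191--1227.
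\bibitem{Vi} B.~Vir\'ag, {\it The heat and the landscape I}, arXiv:2008.07241.
\bibitem{Wu} X.~Wu, {\it The KPZ equation and the directed landscape}, arXiv:2301.00547.
\end{thebibliography}
\end{document}
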